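\documentclass[12pt]{article}

\title{Oriented colourings of planar graphs with 56 colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{fullpage}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\maketitle

\begin{abstract}
In 1994 Raspaud and Sopena showed that every oriented planar graph has an oriented colouring with 80 colours, and it is a long-standing problem to lower this number. We show that 56 colours suffice. We also give antisymmetric flows in a group of order 64 for 3-edge-connected planar digraphs, and in a group of order 1008 for all 3-edge-connected digraphs. The previous bounds were 271 and 157464. One step towards the bound 1008 adapts the inductive proof of Seymour's 6-flow theorem found by DeVos, McDonald and Nurse.
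\end{abstract}

All graphs are finite. A digraph may have loops and parallel edges, while an \emph{oriented graph} is an orientation of a simple graph. Fix a digraph $G=(V,E)$, an additive abelian group $\Gamma$, and a function $\phi:E\to\Gamma$. For $v\in V$ let $\partial\phi(v)$ be the sum of $\phi$ over the edges with tail $v$ minus its sum over the edges with head $v$. We call $\phi$ a $\Gamma$-\emph{flow} if $\partial\phi=0$. The values of $\partial\phi$ add up to zero, so it is enough to check this at all vertices but one. The function $\phi$ is \emph{antisymmetric} if $\phi(E)\cap-\phi(E)=\emptyset$.

An \emph{oriented colouring} of an oriented graph is a proper vertex colouring in which all edges between any two colour classes have the same direction. A map $c:V\to\Gamma$ is a \emph{strong $\Gamma$-colouring} if the function assigning $c(v)-c(u)$ to each edge from $u$ to $v$ is antisymmetric. Every strong colouring is an oriented colouring. For a connected plane graph, strong $\Gamma$-colourings correspond to antisymmetric $\Gamma$-flows of the dual digraph \cite{NR}. Our starting point is the following consequence of Borodin's acyclic 5-colour theorem \cite{Bo}.

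\begin{theorem}[Raspaud and Sopena \cite{RS}]
Every oriented planar graph has an oriented colouring with at most 80 colours.
\end{theorem}

Whether 80 can be lowered is a central open problem on oriented colouring (see the survey \cite{So}), and we know of no earlier improvement. Marshall showed that 18 colours are sometimes needed \cite{M18}, and that every oriented planar graph has a strong $\Z_{271}$-colouring \cite{M271}. We improve both upper bounds.

\begin{theorem}
\label{planar}
Every oriented planar graph has an oriented colouring with at most 56 colours. It also has a strong $\Z_4^3$-colouring.
\end{theorem}

By duality, every 3-edge-connected planar digraph has an antisymmetric $\Z_4^3$-flow. Ne\v{s}et\v{r}il and Raspaud \cite{NR} asked whether a group of bounded order works without planarity. DeVos, Johnson and Seymour \cite{DJS} showed that it does. The order was reduced by DeVos, Ne\v{s}et\v{r}il and Raspaud \cite{DNR}, and then to $2^3 3^9=157464$ by Dvo\v{r}\'ak, Kaiser, Kr\'al' and Sereni \cite{DKKS}. Much smaller groups are known under stronger hypotheses; for instance, Jafari \cite{Ja} obtained $\Z_5$ for 10-edge-connected digraphs. Our second theorem brings the general bound down to 1008.

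\begin{theorem}
\label{general}
Every 3-edge-connected digraph has an antisymmetric flow in $\Z_4\times\Z_6^2\times\Z_7$.
\end{theorem}

We do not determine the best constant in either theorem. In particular, the largest number of colours required by an oriented planar graph is now known only to lie between 18 and 56.

Both proofs resemble in outline that of DeVos, McDonald and Nurse \cite{DMN}, and Lemma~\ref{paley} adapts their induction. To prove Seymour's 6-flow theorem \cite{Se}, they place a $\Z_2$-flow on a path, chosen so as to control the components that remain, and apply induction to those components. A second coordinate is responsible only for edges outside the $\Z_2$-flow, and its boundary is prescribed only up to a symmetry of the group. We use cycles in place of paths, and our second coordinate records the direction of each edge off these cycles. The edges on the cycles then need a separate step. For planar graphs it comes from a theorem on signed bipartite graphs, which also lets us make the second coordinate very small.

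We write $[A]$ for 1 if the statement $A$ holds and for 0 otherwise. A \emph{bond} is a minimal nonempty edge-cut, and a \emph{cycle packing} is the edge set of a union of vertex-disjoint cycles. Directions are ignored when we speak of cycles, cuts and connectivity, unless we say otherwise. Theorem~\ref{planar} rests on two known results. The first is a consequence of the Three Edge Lemma for Tutte cycles.

\begin{theorem}[Thomas and Yu \cite{TY}, Sanders \cite{Sa}]
\label{threeedge}
Let $L$ be a 2-connected plane graph and let $e_1,e_2,e_3$ be edges on the boundary of one face. Then $L$ has a cycle $K$ through $e_1,e_2,e_3$ such that every component of $L-V(K)$ has at most three neighbours on $K$.
\end{theorem}

The second says that every signed bipartite planar simple graph has a homomorphism to $K_{4,4}$ with a negative perfect matching. It was derived from Guenin's edge-colouring theorem \cite{Gu}, and so depends on the Four Colour Theorem. In the form below, $\epsilon$ is the switching, and $\alpha(v)$ names the matching edge that contains the image of $v$.

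\begin{theorem}[Naserasr, Rollov\'a and Sopena \cite{NRS}]
\label{signed}
Let $B$ be a simple bipartite planar graph and let $\sigma:E(B)\to\Z_2$. Then there are maps $\alpha:V(B)\to\Z_2^2$ and $\epsilon:V(B)\to\Z_2$ such that every edge $uv$ satisfies
\[ \sigma(uv)=\epsilon(u)+\epsilon(v)+[\alpha(u)=\alpha(v)]. \]
\end{theorem}

We begin with the planar induction. Its conclusion is the dual of a partition theorem of Thomassen \cite{Th}, found again by Knauer, Rambaud and Ueckerdt \cite{KRU}. We include the short proof, which is the model for Lemma~\ref{paley} below.

\begin{lemma}
\label{packing}
Let $H$ be a 3-connected cubic plane graph and let $r\in V(H)$. Then $H-r$ has a cycle packing $C$ such that every bond of $H$ disjoint from $C$ has exactly three edges.
\end{lemma}

\begin{proof}
We use induction on $|V(H)|$. The graph $H-r$ is 2-connected, and the three neighbours of $r$ lie on the cycle bounding one of its faces. Apply Theorem~\ref{threeedge} to the edges leaving these neighbours in one direction around that cycle. We obtain a cycle $K$ of $H-r$ through all three neighbours. Since $H$ is cubic and 3-edge-connected, every component $D$ of $H-V(K)$, including $\{r\}$, is joined to $K$ by exactly three edges.

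If $D$ has more than one vertex, contract the connected graph $H-V(D)$ to a vertex $r_D$. The result $H_D$ is a smaller 3-connected cubic plane graph, so induction gives a cycle packing $C_D$ in $H_D-r_D$. Let $C$ be the union of $E(K)$ and all the sets $C_D$.

Consider a bond of $H$ disjoint from $C$. One of its sides misses $K$. This side is connected, so it lies in a single component $D$. If $D$ is a single vertex, the bond has three edges. Otherwise it is a bond of $H_D$ disjoint from $C_D$, and again it has three edges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{planar}]
Let $P=(V,E)$ be an oriented planar graph. After adding vertices and arbitrarily directed edges, we may assume that $P$ is a plane triangulation with at least four vertices. Its dual is cubic and 3-connected, so Lemma~\ref{packing} provides a cycle packing $C$ of the dual. The edges dual to $C$ form an edge-cut of $P$. Thus there is a map $s:V\to\{0,1\}$ such that these are exactly the edges whose ends receive different values. Call them \emph{crossing}, call the other edges \emph{inner}, and let $F$ be the spanning subgraph formed by the inner edges. Cycles of $P$ are dual to bonds, so every cycle of $F$ is a triangle. Hence every block of $F$ is a vertex, an edge or a triangle.

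Form a graph $B$ from $P$ by replacing each inner edge $uv$ with a 4-cycle $uxvy$, where $x$ and $y$ are new vertices. (This replacement is used in \cite{NRS2} to encode proper colourings.) The graph $B$ is simple and planar. It is bipartite, because $x$ and $y$ may be put on the side opposite to $u$ and $v$. On a crossing edge with tail $u$ set $\sigma=s(u)$. On each new 4-cycle set $\sigma=1$ on one edge and $\sigma=0$ on the other three. Let $\alpha$ and $\epsilon$ be given by Theorem~\ref{signed}. Then every crossing edge from $u$ to $v$ satisfies
\begin{equation}
\label{cross}
s(u)=\epsilon(u)+\epsilon(v)+[\alpha(u)=\alpha(v)] \pmod 2.
\end{equation}
Suppose an inner edge $uv$ had $\alpha(u)=\alpha(v)$. Adding the equations of Theorem~\ref{signed} around its 4-cycle, we would get 1 on the left, while on the right the terms would cancel in pairs. So $\alpha$ is a proper colouring of $F$.

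Order $V$ by going through each component of $F$ one block at a time, so that each block after the first meets the earlier ones in exactly one vertex. In the first block, list any one vertex first. A triangle then contributes two further vertices. They have different values of $\alpha$, so we may list second one whose value is nonzero. The resulting order has the following property.
\begin{itemize}
\item[$(*)$] Every vertex $w$ has at most two earlier neighbours in $F$. If it has two, say $u$ and $v$, then $\alpha(u),\alpha(v),\alpha(w)$ are distinct and $\alpha(w)\neq0$.
\end{itemize}

We now construct the colouring with 56 colours. Fix a linear order $<$ on $\Z_2^2$. For distinct $i,j\in\Z_2^2$ choose a nonzero linear map $\lambda_{ij}:\Z_2^2\to\Z_2$ as follows. For $i=0$, every $\lambda_{0j}$ is the first coordinate. For each $i\neq0$, the three maps $\lambda_{ij}$ are distinct, so any two of them are linearly independent. We claim that there is a map $b:V\to\Z_2^2$ such that $b(v)\in\Z_2\times\{0\}$ whenever $\alpha(v)=0$, and every inner edge from $u$ to $v$ satisfies
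\begin{equation}
\label{inner}
\lambda_{\alpha(u)\alpha(v)}\big(b(u)\big)+\lambda_{\alpha(v)\alpha(u)}\big(b(v)\big)=[\alpha(u)<\alpha(v)].
\end{equation}
Indeed, choose the values of $b$ in the order above. By $(*)$, each new value $b(w)$ must satisfy at most two equations. A single equation can always be solved, even under the restriction imposed when $\alpha(w)=0$. If there are two, then $\alpha(w)\ne0$ and the two maps applied to $b(w)$ are independent, so there is a solution.

Give each vertex $v$ the colour $(s(v),\epsilon(v),\alpha(v),b(v))$. At most $2\cdot2\cdot(2+4+4+4)=56$ colours are used. Adjacent vertices differ in $s$ or in $\alpha$, so the colouring is proper. The edges between two given colour classes are all crossing or all inner. In each of (\ref{cross}) and (\ref{inner}), exchanging $u$ and $v$ changes one side of the equation and preserves the other. Hence all these edges have the same direction, and the colouring is oriented.

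For the strong colouring we keep $s,\epsilon,\alpha$ and choose a new $b$. For $y=(y_1,y_2)\in\Z_4^2$ let $\bar y\in\Z_2^2$ be its reduction modulo 2. Define homomorphisms from $\Z_4^2$ to $\Z_4$ by
\[ \mu_{(1,0)}(y)=y_1,\qquad \mu_{(1,1)}(y)=y_2,\qquad \mu_{(0,1)}(y)=y_1+y_2 . \]
Modulo 2 these are the three nonzero linear maps, and $\mu_{\bar y}(y)=\pm1$ whenever $\bar y\neq0$. Let $A$ consist of the pairs $(x,y)\in\Z_4\times\Z_4^2$ satisfying one of the following:
\begin{itemize}
\item $x=1$ and $\bar y\neq0$;
\item $x=-1$ and $\bar y=0$;
\item $x\in\{0,2\}$, $\bar y\neq0$ and $\mu_{\bar y}(y)=1$.
\end{itemize}
Negation preserves $\bar y$ and the parity of $x$, so $A\cap-A=\emptyset$. Regarding the coordinates of $\epsilon,\alpha,b$ as elements of $\{0,1\}$, put
\[ c(v)=\big(s(v)+2\epsilon(v),\ \alpha(v)+2b(v)\big)\in\Z_4\times\Z_4^2 . \]
Take an edge from $u$ to $v$ and write $c(v)-c(u)=(x,y)$, so that $\bar y=\alpha(u)+\alpha(v)$. If the edge is crossing, then (\ref{cross}) gives
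\[ x=1+2\big(s(u)+\epsilon(u)+\epsilon(v)\big)=1+2\,[\bar y=0], \]
so $(x,y)\in A$ for every choice of $b$. If the edge is inner, then $x\in\{0,2\}$ and $\bar y\neq0$. Here $(x,y)\in A$ precisely when $\mu_{\bar y}(b(u)+b(v))$ has a prescribed parity. By $(*)$, the at most two edges joining a vertex to its earlier neighbours in $F$ have different values of $\bar y$, and so give independent equations. We may therefore choose $b:V\to\Z_2^2$ in order so that $(x,y)\in A$ for every edge. Then $c$ is a strong $\Z_4^3$-colouring.
\end{proof}

The first construction treats the direction of an edge simply as one bit. If the edges of a simple planar graph are instead coloured by $\Z_2$, we may use these colours for the left side of (\ref{cross}) and the right side of (\ref{inner}). This gives a proper vertex colouring with 56 colours in which the colour of each edge is determined by the colours of its ends; the bound in \cite{AM} is 80. For signed graphs we may switch at the vertices with $\epsilon=1$ before choosing $b$, and then omit $\epsilon$. This gives 28 colours; the bound in \cite{OPS} is 40.

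Tutte cycles are not available for Theorem~\ref{general}, and here we stay closer to \cite{DMN}. Let $Q=\{1,2,4\}$ be the multiplicative group of nonzero squares in $\Z_7$. Then $Q\cap-Q=\emptyset$, and each of $Q+Q$, $Q-Q$ and $-Q-Q$ contains every nonzero element. In the next lemma, the edges at $r$ prescribe the boundary of a function on $H-r$ up to multiplication by elements of $Q$. Such multiplications play the part of the sign change in \cite{DMN}.

\begin{lemma}
\label{paley}
Let $H$ be a 3-edge-connected digraph in which every vertex other than $r$ has degree 3. Then there are a cycle packing $C$ of $H-r$ and a $\Z_7$-flow $\phi$ of $H$ such that $\phi(e)\in Q$ for every $e\notin C$.
\end{lemma}

\begin{proof}
We use induction on $|V(H)|$. Loops at $r$ may be given the value 1 and deleted. If $H$ has two vertices, use the values $1,2,4$ or $1,1,2$ on its three edges, according to their directions. So assume $|V(H)|\ge3$, and let $L=H-r$.

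Suppose $V(L)$ has a partition into nonempty sets $D_1,D_2$ with at most one edge between them. For $i=1,2$, identify $D_{3-i}$ with $r$ and apply induction to obtain $C_i$ and $\phi_i$. If an edge joins $D_1$ to $D_2$, it has a value in $Q$ under both flows, so we may multiply $\phi_2$ by an element of $Q$ to make these values agree. Now take $C=C_1\cup C_2$ and use $\phi_i$ on the edges meeting $D_i$.

We may therefore assume that $L$ is 2-edge-connected. Let $U$ be the set of neighbours of $r$. These are the vertices of degree 2 in $L$, and each has one edge to $r$, so $|U|\ge3$. Since $L$ has maximum degree at most 3, it is 2-connected. We claim that $L$ has a cycle $K$ satisfying one of the following:
\begin{itemize}
\item[(a)] $K$ contains at least three vertices of $U$;
\item[(b)] $K$ contains exactly two vertices of $U$, and some component of $L-V(K)$ contains exactly one.
\end{itemize}

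Assume that no cycle satisfies (a). Choose a cycle $K$ through two vertices of $U$ and a component $D$ of $L-V(K)$ meeting $U$, with $|V(D)|$ as small as possible. Suppose that $D$ contains distinct vertices $u,w\in U$. By Menger's theorem there is a path $R$ through $u$ with its interior in $D$ and its two ends on $K$. Thus $K\cup R$ consists of three internally disjoint paths, or \emph{branches}, with common ends $p,q\notin U$. Since (a) fails, each branch contains exactly one vertex of $U$. In particular, $w$ lies in a component $D'$ of $L-V(K\cup R)$, and $D'$ is smaller than $D$.

Neither $p$ nor $q$ has a neighbour in $D'$. If some branch had no neighbour of $D'$ in its interior, then $D'$ and the cycle formed by the other two branches would contradict our choice. So $D'$ has neighbours inside all three branches. Choose a path $R'$ through $w$ with its interior in $D'$ and its two ends on $K\cup R$. If both ends lie on one branch, take a path through $D'$ from another branch to the interior of $R'$, and use it to replace the part of $R'$ on one side of its endpoint, keeping $w$. We may thus assume that $R'$ has ends $x$ and $y$ inside different branches $R_1$ and $R_2$. By symmetry, the vertex of $U$ on $R_1$ lies between $x$ and $p$. Follow $R_1$ from $x$ to $p$, the third branch from $p$ to $q$, $R_2$ from $q$ to $y$, and $R'$ back to $x$. This cycle contains three vertices of $U$, a contradiction. So (b) holds, and the claim is proved.

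Identify $V(K)$ with $r$ and apply induction to obtain $C'$ and $\phi'$. Put $C=C'\cup E(K)$. Let $\phi$ agree with $\phi'$ on every edge with an end outside $V(K)\cup\{r\}$, and give each chord of $K$ the value 1. Let $t$ be the contribution to $\partial\phi(r)$ of the edges between $r$ and $U\setminus V(K)$. In case (b) we can arrange that $t\neq0$. To do so, multiply $\phi$ by a suitable element of $Q$ on all edges meeting the component given by (b). This changes just one term of $t$, which runs through three distinct values.

Next we assign values in $Q$ to the edges between $r$ and $K$ so that they contribute $-t$ to $\partial\phi(r)$. Two edges can contribute any nonzero amount, whatever their directions, and this settles case (b). In case (a), first assign all but two of these edges so that the amount still required is nonzero. Now $\partial\phi$ vanishes outside $V(K)$, so its sum over $V(K)$ is zero. Assigning values to the edges of $K$ in cyclic order completes $\phi$ to a flow.
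\end{proof}

It remains to deal with the edges of $C$. The device of recognising a set of edges as the zero set of a flow, obtained by applying Seymour's theorem to its complement, comes from \cite{DJS,DNR}.

\begin{proof}[Proof of Theorem \ref{general}]
The one-vertex case is trivial. Every other 3-edge-connected graph arises from a 3-edge-connected cubic graph by contracting edges (see \cite[Lemma~2.1]{DLMS}), and contraction preserves antisymmetric flows. So we may assume that our digraph $G=(V,E)$ is cubic. Let $C$ and $\phi$ be given by Lemma~\ref{paley}.

Give each cycle of $C$ an auxiliary cyclic orientation, and let $G^*$ be the digraph with this orientation obtained by contracting $E\setminus C$. Every cut of $G^*$ has equally many edges in the two directions, and has at least three edges, so it has at least two in each direction. By Edmonds' branching theorem \cite{Ed}, $G^*$ has two edge-disjoint spanning trees $O_1,O_2$ directed away from a vertex $z$. It likewise has two edge-disjoint spanning trees $I_1,I_2$ directed towards $z$.

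Let $\psi$ be a $\Z_4$-flow of $G$ with values $\pm1$ on $C$ and $0$ elsewhere. The edges of $O_2$ together with $E\setminus C$ form a connected spanning subgraph of $G$. For each $e\in C\setminus O_2$ with $\psi(e)=-1$, add 2 to $\psi$ around a cycle consisting of $e$ and edges of that subgraph. Afterwards $\psi$ is still odd exactly on $C$, and the set $W=\{e:\psi(e)=-1\}$ is contained in $O_2$.

Put $W_1=W\setminus I_1$ and $W_2=W\cap I_1$. For $i=1,2$, the digraph $G^*-W_i$ contains $O_1\cup I_i$, so it is strongly connected and hence 2-edge-connected. By Seymour's theorem \cite{Se} it has a nowhere-zero $\Z_6$-flow. Extend this flow by zero on $W_i$, return to the original directions, and extend it over the contracted edges. We get a $\Z_6$-flow $\eta_i$ of $G$ whose zero set within $C$ is exactly $W_i$.

Now every edge $e$ satisfies one of the following:
\begin{itemize}
\item $\psi(e)\in\{0,2\}$ and $\phi(e)\in Q$;
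\item $\psi(e)=1$, and neither $\eta_1(e)$ nor $\eta_2(e)$ is zero;
\item $\psi(e)=-1$, and $\eta_1(e)$ or $\eta_2(e)$ is zero.
\end{itemize}
The set of elements of $\Z_4\times\Z_6^2\times\Z_7$ described by these conditions is disjoint from its negative. Hence $(\psi,\eta_1,\eta_2,\phi)$ is an antisymmetric flow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} N. Alon and T. H. Marshall, Homomorphisms of edge-colored graphs and Coxeter groups, \emph{J. Algebraic Combin.} 8 (1998), 5--13.

\bibitem{Bo} O. V. Borodin, On acyclic colorings of planar graphs, \emph{Discrete Math.} 25 (1979), 211--236.

\bibitem{DJS} M. DeVos, T. Johnson and P. Seymour, Cut coloring and circuit covering, manuscript.

\bibitem{DLMS} M. DeVos, R. Langhede, B. Mohar and R. \v{S}\'amal, Many flows in the group connectivity setting, arXiv:2005.09767.

\bibitem{DMN} M. DeVos, J. McDonald and K. Nurse, Another proof of Seymour's 6-flow theorem, arXiv preprint, February 2023.

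\bibitem{DNR} M. DeVos, J. Ne\v{s}et\v{r}il and A. Raspaud, Antisymmetric flows and edge-connectivity, \emph{Discrete Math.} 276 (2004), 161--167.

\bibitem{DKKS} Z. Dvo\v{r}\'ak, T. Kaiser, D. Kr\'al' and J.-S. Sereni, A note on antisymmetric flows in graphs, \emph{European J. Combin.} 31 (2010), 320--324.

\bibitem{Ed} J. Edmonds, Edge-disjoint branchings, in \emph{Combinatorial Algorithms} (R. Rustin, ed.), 1973, 91--96.

\bibitem{Gu} B. Guenin, Packing $T$-joins and edge colouring in planar graphs, manuscript.

\bibitem{Ja} A. Jafari, The modular Nash--Williams theorem, arXiv:2610.07034.

\bibitem{KRU} K. Knauer, C. Rambaud and T. Ueckerdt, Partitioning a planar graph into two triangle-forests, arXiv preprint, 2024.

\bibitem{M271} T. H. Marshall, Antisymmetric flows on planar graphs, \emph{J. Graph Theory} 52 (2006), 200--210.

\bibitem{M18} T. H. Marshall, On oriented graphs with certain extension properties, \emph{Ars Combin.} 120 (2015), 223--236.

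\bibitem{NRS} R. Naserasr, E. Rollov\'a and \'E. Sopena, Homomorphisms of planar signed graphs to signed projective cubes, \emph{Discrete Math. Theor. Comput. Sci.} 15(3) (2013), 1--12.

\bibitem{NRS2} R. Naserasr, E. Rollov\'a and \'E. Sopena, Homomorphisms of signed graphs, \emph{J. Graph Theory} 79 (2015), 178--212.

\bibitem{NR} J. Ne\v{s}et\v{r}il and A. Raspaud, Antisymmetric flows and strong colourings of oriented graphs, \emph{Ann. Inst. Fourier} 49 (1999), 1037--1056.

\bibitem{OPS} P. Ochem, A. Pinlou and S. Sen, Homomorphisms of 2-edge-colored triangle-free planar graphs, \emph{J. Graph Theory} 85 (2017), 258--277.

\bibitem{RS} A. Raspaud and \'E. Sopena, Good and semi-strong colorings of oriented planar graphs, \emph{Inform. Process. Lett.} 51 (1994), 171--174.

\bibitem{Sa} D. P. Sanders, On Hamilton cycles in certain planar graphs, \emph{J. Graph Theory} 21 (1996), 43--50.

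\bibitem{Se} P. D. Seymour, Nowhere-zero 6-flows, \emph{J. Combin. Theory Ser. B} 30 (1981), 130--135.

\bibitem{So} \'E. Sopena, Homomorphisms and colourings of oriented graphs: an updated survey, \emph{Discrete Math.} 339 (2016), 1993--2005.

\bibitem{TY} R. Thomas and X. Yu, 4-connected projective-planar graphs are Hamiltonian, \emph{J. Combin. Theory Ser. B} 62 (1994), 114--132.

\bibitem{Th} C. Thomassen, Decomposing a planar graph into degenerate graphs, \emph{J. Combin. Theory Ser. B} 65 (1995), 305--314.

\end{thebibliography}

\end{document}
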